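# Infinitely Many Sinks for Cubic Hénon Maps with Zero Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Hénon family contains maps of arbitrarily small Jacobian that have zero topological entropy and infinitely many sinks. Thus the Newhouse phenomenon occurs for polynomial automorphisms without any horseshoe, and the description of the boundary of chaos for Hénon-like maps with one fold fails for two folds. The cause is that two-dimensional renormalization creates new critical points. The proof rests on two tools, "the splitting estimate" and "the return arc".

## 1 Introduction

A cubic Hénon map is a polynomial automorphism of the plane of the form

$$H(x,y)=(x^3-a_1x+a_2-by,\;x).\tag{1.1}$$

Its Jacobian is $b$. By the entropy of $H$ we mean the topological entropy on the compact set of real points with bounded orbit. For $b=0$ the dynamics is that of a cubic polynomial. We ask how much of the one-dimensional picture survives at the boundary of chaos when $b$ is small but not zero.

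In one dimension, the critical points control the attractors. A cubic polynomial has at most two attracting cycles. An analytic interval map has no wandering interval, and the periods of its attracting cycles are bounded [MS].

For strongly dissipative maps with one fold, the same picture holds at the boundary of chaos. The renormalizations converge to the Feigenbaum map [CLM]. Orbits converge to a saddle cycle or to a single Cantor attractor [LM]. Ou [O] proved that there are no wandering domains.

With positive entropy the picture breaks down. Homoclinic tangencies produce infinitely many sinks [N] and wandering domains [BB].

For zero entropy in general, Crovisier, Pujals and Tresser [CPT] showed that a mildly dissipative disk map is generalized Morse–Smale or infinitely renormalizable. They point out that for interval maps the number of nested sequences of renormalization domains is bounded by the number of critical points, and that no result of this type is known for surfaces. Crovisier, Lyubich, Pujals and Yang [CLPY] proved that the renormalizations become one-dimensional when there is a single regular critical point. It is natural to expect that a strongly dissipative analytic map with zero entropy has finitely many attractors, like the interval map that it perturbs.

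The main result, Theorem 8.1, shows that this is false.

**Theorem.** *There are uncountably many cubic Hénon maps, with arbitrarily small Jacobian of either sign, that have zero entropy and infinitely many sinks.*

To our knowledge, these are the first dissipative analytic surface diffeomorphisms known to have zero entropy and sinks of unbounded period. We do not decide whether they have wandering domains. The argument uses all three parameters, so it does not apply to the quadratic family.

The mechanism is as follows. Two consecutive folds compose to $(x^2+p)^2+c$. This map has three critical points but only two critical values. In the plane, the second fold remembers on which side of the first one the orbit passed. This adds an odd term $\sigma x$, where $\sigma$ is roughly the Jacobian between the two folds. The term is tiny, but it grows by a definite factor at each period doubling. When it reaches order one, the return map has three independent critical values. We spend one on a sink, line up the other two again, and repeat.

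Two tools make this work. The *splitting estimate* shows that $\sigma$ does not vanish and that it depends very sensitively on $b$. The *return arc* is a curve in the unstable manifold of the quartic Feigenbaum map along which two critical points are lined up and the odd term varies.

Several ideas come from earlier work. The quartic accumulation point of period doubling was found by Chang, Wortis and Wright [CWW]. Kuznetsov [K] observed numerically that its odd unstable direction is excited in two-dimensional maps. The comparison of the Jacobian term with the folding term is the idea behind Ou's bad region [O]. The renormalization in Section 5 adapts that of [CLM], and Lemma 4.1 adapts Lyubich's horizontal–vertical decomposition [L].

### Outline of the article

Sections 2 and 3 collect the one-dimensional preliminaries. Section 4 treats the degenerate case and constructs the return arc. Section 5 defines renormalization in the plane and controls the entropy. Section 6 proves the splitting estimate. Section 7 contains the inductive step, and Section 8 concludes.

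## 2 Notations

Domains are symmetric with respect to the real axis. Holomorphic families are real for real parameters. The space of bounded holomorphic functions on $\Omega$, with the sup norm, is $\mathcal B(\Omega)$.

A *marked domain* for $f\in\mathcal B(\Omega)$ is a triple $(\Omega,\mathcal N,I)$. Here $I$ is a compact real interval, $\mathcal N\Subset\Omega$ is a connected neighborhood of $I$, and $f(\overline{\mathcal N})\subset\Omega$.

We use four classical facts about analytic interval maps [MS, MT].

1. There are no wandering intervals.
2. (Singer) If the Schwarzian derivative is nonpositive and the map has a critical point, then the immediate basin of a non-repelling cycle contains a critical point or an endpoint of the interval.
3. (Mañé) A compact invariant set with no critical point and no non-repelling cycle is a hyperbolic repeller.
4. (Thurston) Every piecewise monotone pattern whose turning points are periodic is realized by a real polynomial with real critical points, unique up to affine conjugacy.

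## 3 Quartic Maps

### 3.1 Itineraries

**Definition 3.1.** Let $(\Omega,\mathcal N,I)$ be a marked domain for a real map $f$. An *itinerary* of period $M$ consists of an affine map $a$ and a marked domain $(\hat\Omega,\hat{\mathcal N},\hat I)$ for the return map $\hat f=a^{-1}\circ f^M\circ a$. It has *one fold* or *two folds* according as $r=M-1$ or $r=M-2$ in the following conditions.

1. The forward pieces $f^i(a(\hat\Omega))$, $0\le i<M$, are compactly contained in $\mathcal N$.
2. There are maps $\psi_0=a,\psi_1,\dots,\psi_r$, univalent near the closure of $\hat\Omega$, with $f\circ\psi_{i+1}=\psi_i$. The backward pieces $\psi_i(\hat\Omega)$ are compactly contained in $\mathcal N$.
3. $\hat f(\hat I)\subset\operatorname{int}\hat I$, and $\psi_i\circ\hat f=f^{M-i}\circ a$ on $\hat{\mathcal N}$.

An itinerary persists under small changes of $f$ and $a$.

It is *simple* if, for some finite set of hyperbolic attracting cycles, the following holds. The points whose orbits stay in $I$, never enter $a(\hat I)$ and are not attracted to these cycles form a hyperbolic repeller $Y$ of zero entropy.

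### 3.2 The fixed point of the renormalization operator

Suppose that $f'$ has three zeros near $0$. We call $f$ *normalized* if

$$f'(z)=4u(z)(z^3+pz+q),\qquad u(0)=1,$$

with $u\ne0$ near $0$. A map close to a normalized one has a unique normalized conjugate by an affine map near the identity. This defines holomorphic functions $p(f)$ and $q(f)$. The three critical points coincide exactly when $p=q=0$.

We quote the renormalization theory for critical order four. Existence is due to H. Epstein [E]. Complex bounds and convergence are due to Sullivan and McMullen [S, M]. Hyperbolicity was proved by Lyubich [L] for order two. For higher order it follows from the contraction along hybrid classes [AL] and the existence of an expanding eigenvalue [EE].

**Theorem 3.2.** *There are $\alpha<-1$ and an even real polynomial-like map $g:U\to V$ of degree four such that*

$$g(z)=g(0)+z^4+O(z^6),\qquad g(z)=\alpha\, g(g(z/\alpha)).$$

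*Its Schwarzian derivative is nonpositive. It has a marked domain $(\Omega,\mathcal N,I)$ with $\Omega=-\Omega$, $\mathcal N\Subset U$, $V\Subset\Omega$ and $g(I)\subset\operatorname{int}I$, for which the following hold.*

1. *Let $f$ be an analytic unimodal map, infinitely period-doubling renormalizable, with a critical point of order four. For large $n$, the normalized rescaling of $f^{2^n}$ at the critical point is the return map of a one-fold itinerary onto $(\Omega,\mathcal N,I)$. As $n\to\infty$, the pieces shrink to the postcritical set and the return maps converge to $g$ in $\mathcal B(\Omega)$.*
2. *For large $m$, let $Rf$ be the normalized rescaling of $f^{2^m}$. Then $R$ is a compact holomorphic operator near $g$. On the submanifold $\{p=q=0\}$, the fixed point $g$ is hyperbolic, with a one-dimensional unstable manifold of even maps. Its local stable manifold contains every real infinitely renormalizable map of this submanifold close to $g$.*

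Fix a large odd $m\ge3$ and put $\Lambda=\alpha^m<-1$. Note that $Rf$ does not change when $f$ is conjugated by an affine map near the identity.

### 3.3 The unfolding of the critical point

The critical points of $f^{2^m}$ near $0$ are those of $f$. Hence

$$p(Rf)=A(f)^2p(f),\qquad q(Rf)=A(f)^3q(f),\tag{3.1}$$

where the scaling factor $A$ is holomorphic and $A(g)=\Lambda$. Therefore $g$ is a hyperbolic fixed point of $R$ in the whole space $\mathcal B(\Omega)$, with three unstable directions.

Fix a small box around $g$ adapted to the hyperbolic splitting. Let $W^s$ and $W^u$ be the local invariant manifolds in this box. There is a holomorphic function $\ell$, with $d\ell,dp,dq$ independent, such that

$$W^s=\{\ell=p=q=0\}.$$

On $W^u$ define

$$q_\infty(\xi)=\lim_{k\to\infty}\Lambda^{3k}q(R^{-k}\xi)=q(\xi)\prod_{j\ge1}\Big(\frac{\Lambda}{A(R^{-j}\xi)}\Big)^3.\tag{3.2}$$

**Lemma 3.3.** *A map $\xi\in W^u$ satisfies $q_\infty(\xi)=0$ if and only if it is even.*

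*Proof.* By (3.2), $q_\infty$ and $q$ have the same zeros, and even maps have $q=0$. The even maps form an invariant subspace with two unstable directions. Its unstable manifold lies in the surface $W^u\cap\{q=0\}$, so the two agree near $g$. Both sets are invariant, so they agree on $W^u$. ∎

## 4 The Degenerate Case

### 4.1 Double folds

A real map $f$ has a *double fold* at $(c,c')$ if:

- $c$ and $c'$ are distinct nondegenerate critical points, and $f(c)=c'$;
- $f^2$ is an infinitely period-doubling renormalizable unimodal map on an interval $J$ around $c$;
- $J$ and $f(J)$ have disjoint interiors.

The critical point of $f^2|_J$ has order four. By Theorem 3.2, $f$ has a two-fold itinerary onto $(\Omega,\mathcal N,I)$ whose return map lies in $W^s$, as close to $g$ as we wish. We write $\mathcal E$ for the return operator of this itinerary, defined on maps near $f$.

A real map is *doubled $n$ times* if there are nested intervals $I_1\supset\dots\supset I_n$ with the following properties. Each $I_j$ contains all the critical points. The first $2^j$ iterates of $I_j$ have disjoint interiors. The map $f^{2^j}$ sends $I_j$ into itself and $\partial I_j$ to one point of $\partial I_j$.

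The return map to $I_n$ is the *$n$-th doubling*. When it has three critical points $c_1<c_2<c_3$, we orient it so that $c_1$ and $c_3$ are minima.

### 4.2 Transversality

Let $f:U\to V$ be polynomial-like of degree $d$, holomorphic near $\overline U$, with connected filled Julia set $\mathcal K$. A holomorphic function $v$ on $U$ is *horizontal* if

$$v=\zeta\circ f-f'\zeta$$

for a continuous vector field $\zeta$ on $\mathbb C$ that vanishes at infinity and has bounded $\bar\partial\zeta$.

**Lemma 4.1.** *Among the functions $v$ holomorphic near $\overline U$, there is a subspace of codimension at most $d-1$ that consists of horizontal vectors with $\|\bar\partial\zeta\|_\infty\le C\|v\|$. The constant is locally uniform in $f$. If $f$ is a polynomial, then every $v$ is the sum of a horizontal vector and a polynomial of degree at most $d-2$.*

*Proof.* Let $\chi$ be a cutoff function that equals $1$ near $\partial U$ and vanishes near $\partial V$ and outside $V$. Put $\zeta_1=-\chi v/f'$ outside $U$. Extend $\zeta_1$ to $U\setminus\mathcal K$ by the equation $v=\zeta_1\circ f-f'\zeta_1$.

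The Beltrami differential $\bar\partial\zeta_1$ is $f$-invariant, so it is bounded by $C\|v\|$. Extend it by zero on $\mathcal K$, and let $\zeta$ be its Cauchy transform. Then $v_0=\zeta\circ f-f'\zeta$ is holomorphic on $U$. The function $\gamma=\zeta_1-\zeta$ is holomorphic off $\mathcal K$, vanishes at infinity, and satisfies

$$v-v_0=\gamma\circ f-f'\gamma\quad\text{on }U\setminus\mathcal K.\tag{4.1}$$

If $f$ is a polynomial, the right side extends to an entire function of size $O(|z|^{d-2})$. This proves the last claim.

It remains to show that the functions $\gamma$ span a space of dimension at most $d-1$. Let $\mathcal A$ be the space of integrable holomorphic functions on $V$. Let $\mathcal A_0$ be the subspace of those divisible by $f'$; it has codimension $d-1$. The operator

$$f_*\psi(w)=\sum_{f(z)=w}\frac{\psi(z)}{f'(z)^2}$$

is compact from $\mathcal A_0$ to $\mathcal A$. It strictly decreases the $L^1$ norm, because $U\Subset V$. So $1-f_*$ is injective and its range has codimension $d-1$.

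Multiply (4.1) by $\psi/f'$ and integrate around $\mathcal K$. This gives $\oint\gamma\,(\psi-f_*\psi)\,dz=0$. The functional $\psi\mapsto\oint\gamma\psi\,dz$ determines $\gamma$, and the bound follows. ∎

**Proposition 4.2.** *Consider one of the following families.*

1. *The cubic polynomials $x^3-a_1x+a_2$, at a real point with a double fold.*
2. *The manifold $W^u$, at a real point $\xi$ that is doubled $n_0$ times and whose $n_0$-th doubling has a double fold.*

*Let $\mathcal F$ be the return operator along the double fold. Then $(\ell,p)\circ\mathcal F$ has rank two on the family.*

*Proof.* In case 2 we may replace $\xi$ by $R^{-n}\xi$ for any $n$, since $R$ is locally biholomorphic on $W^u$. Call the base map $f$. It is polynomial-like with connected Julia set.

*Horizontal vectors are bounded.* Let $v$ be horizontal, and let $\hat f=a^{-1}f^Ma$ be a return map lying in the box. The variation of $\hat f$ is $\zeta_a\circ\hat f-\hat f'\zeta_a$, where $\zeta_a=a^*\zeta$.

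We have $\|\bar\partial\zeta_a\|_\infty=\|\bar\partial\zeta\|_\infty$. So on a fixed compact set, $\zeta_a$ is an affine field plus a field bounded by $C\|\bar\partial\zeta\|_\infty$. The derivative $DR$ annihilates the affine part. Hence the variation of $R\hat f$ is at most $C\|\bar\partial\zeta\|_\infty$, with $C$ independent of the itinerary.

In particular, $D\mathcal F v$ has a bounded forward orbit under $DR$. It is therefore tangent to $W^s$, and $d(\ell,p)\circ D\mathcal F$ vanishes on horizontal vectors.

*The family is complementary to them.* In case 1 this is Lemma 4.1. In case 2, vectors in the subspace of Lemma 4.1 are expanded by $DR^n$ by a factor bounded independently of $n$. Vectors tangent to $W^u$ are expanded exponentially. For large $n$ the two subspaces meet trivially, and so they span $\mathcal B(\Omega)$.

*The rank is two on all perturbations.* Let $M$ be the period of $\mathcal F$. The convex hulls of the $M$ parts of the postcritical Cantor set are disjoint intervals. Surround them by small disjoint topological disks. For large $k$, the pieces of $R^k\mathcal F$ lie in these disks. By Runge's theorem, we may therefore prescribe $v$ independently on each disk.

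Let $c$ be the first fold. A perturbation $v$ on the disk containing $c$ changes $f^M$ by $(f^{M-1})'(f(x))\,v(x)$. The first factor has a double zero at $c$ and no other zero in the disk. A constant perturbation on the disk containing the second fold changes $f^M$ by a function that is nonzero at $c$ and has zero derivative there.

Together these realize every variation $e$ of the return map with $e'(0)=0$, that is, with $dq(e)=0$. On this hyperplane $(d\ell,dp)$ has rank two. Since $W^s$ is invariant and $DR^k$ is invertible on the directions normal to it, the claim follows. ∎

### 4.3 The return arc

**Lemma 4.3.** *For each $n\ge2$ there is an arc $\Gamma_n$ of real monic centered quartic polynomials with the following properties. Each polynomial is doubled $n$ times. Its $n$-th doubling $G$ has critical points $c_1<c_2<c_3$, and:*

- *$G(c_2)=c_3$;*
- *$G^2$ is unimodal on an invariant interval around $c_2$, and $c_2$ lies on its period-doubling cycle of period $2^n$;*
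- *$c_1\le G(c_1)\le G(c_3)$.*

*At one end of $\Gamma_n$ we have $G(c_1)=c_1$. At the other end the polynomial is even.*

*Proof.* By Thurston's theorem, exactly one such polynomial $P$ has $G(c_1)=c_1$.

A relation $f^t(c)=c'$ between nondegenerate critical points is preserved to first order by horizontal vectors. Indeed, the variation of $f^t(c)$ telescopes to $\zeta(c')$, and the velocity of $c'$ is $-v'(c')/f''(c')=\zeta(c')$.

Relations with distinct targets $c'$ are independent on the space of all polynomials $v$. To see this, take $v=0$ on the orbits and prescribe $v'(c')$. By Lemma 4.1, they are independent on the quartic family. So the two relations between $c_2$ and $c_3$ define a smooth curve, which crosses $\{G(c_1)=c_1\}$ transversally at $P$.

Follow this curve from $P$ into the region $G(c_1)>c_1$. While $c_1\le G(c_1)\le G(c_3)$, the interval $[c_1,c_3]$ is $G$-invariant and lies in the interior of $I_n$. The periodic endpoints of all the intervals involved are repelling, by Singer's theorem. Thus the doubling structure is open along the curve.

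It is also closed. A superattracting cycle cannot degenerate, and $G(c_1)\le G(c_3)<G(c_2)$ keeps $c_1$ away from $c_2$. The polynomials stay in a compact set, since their critical orbits are bounded.

Hence the curve reaches one of the two equalities. By uniqueness it is not $G(c_1)=c_1$. So $G(c_1)=G(c_3)$, and a centered quartic with equal outer critical values is even. ∎

**Proposition 4.4 (Return point).** *There are an integer $n_0$ and a real map $\xi_*$ in the interior of $W^u$, with nonpositive Schwarzian derivative, that satisfy the following.*

1. *The map $\xi_*$ is doubled $n_0$ times. Its doubling $G_*$ has critical points $c_1<c_2<c_3$ and a double fold at $(c_2,c_3)$. The point $c_1$ is attracted to an attracting fixed point close to it.*
2. *$q_\infty(\xi_*)\neq0$, and the functions $\ell\circ\mathcal F$, $p\circ\mathcal F$, $q_\infty$ are local coordinates on $W^u$ at $\xi_*$.*

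*Proof.* We begin with a remark on limits. Suppose that maps with three real critical points are doubled more and more times and converge. The limit is then doubled infinitely often. None of its intervals is degenerate, since that would give a superattracting cycle of bounded period attracting all the critical points of nearby maps. The intervals shrink to a point, because there are no wandering intervals. So the limit is infinitely renormalizable with a single critical point of order four.

In particular, the arcs $\Gamma_n$ converge to the Feigenbaum polynomial $z^4+c$, which is unique [S]. By Theorem 3.2, one fixed itinerary sends them into the box. They then stay there for a number of iterates of $R$ that tends to infinity.

We claim that they do not leave the box until boundedly many of the $n$ doublings remain. Otherwise the last iterates in the box accumulate on a point of the closure of $W^u$ other than $g$. By the remark and Theorem 3.2(2), that point lies on the local stable manifold. This is impossible.

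So, for a fixed $n_0$ and along a subsequence, the renormalizations of $\Gamma_n$ with $n_0$ doublings remaining converge to a continuum $\Gamma\subset W^u$. Increasing $n_0$, we may assume that $\Gamma$ lies in the interior.

Every $\xi\in\Gamma$ has nonpositive Schwarzian derivative and is doubled $n_0$ times. Its doubling has a double fold at $(c_2,c_3)$. Here $c_2\ne c_3$ by the superattracting argument above, and $c_1\neq c_2$ because $G(c_1)\le G(c_3)$.

By Theorem 3.2(2), $\Gamma$ is locally contained in $\{\ell\circ\mathcal F=p\circ\mathcal F=0\}$. By Proposition 4.2, this set is a regular analytic curve. So $\Gamma$ is a connected subset of an analytic curve.

The continuum $\Gamma$ contains an even map, where $q_\infty=0$. It also contains a map with $G(c_1)=c_1<G(c_3)$. That map is not even, so $q_\infty\ne0$ there by Lemma 3.3. Hence $q_\infty$ is not constant on any subarc of $\Gamma$. Choose $\xi_*\in\Gamma$ near the second map, at a point where $q_\infty$ and its derivative along $\Gamma$ are nonzero. ∎

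Let $\mathcal G$ be the one-fold itinerary from $\xi_*$ to $G_*$. Its target is a small neighborhood of a trapping interval that contains the three critical points. Then $\mathcal F=\mathcal E\circ\mathcal G$.

We also fix a cubic polynomial with a double fold. It exists as a limit of cubics whose two critical points follow the pattern of $c_2,c_3$ in Lemma 4.3. We mark it with a large interval $I$.

**Lemma 4.5.** *The following itineraries are simple: $R$ at $g$, $\mathcal G$ at $\xi_*$, $\mathcal E$ at $G_*$, and $\mathcal E$ at the cubic.*

*Proof.* Each critical point enters the interior of $a(\hat I)$ or is attracted to a hyperbolic fixed point. By the theorems of Singer and Mañé, $Y$ is a hyperbolic repeller. At each doubling, a recurrent orbit that avoids the next cycle of intervals stays on a single monotone branch of the current return map. For $G_*$ and the cubic, the same holds outside $J\cup f(J)$. So $Y$ has zero entropy. ∎

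## 5 Hénon-like Maps

Fix a disk $\Delta$ about $0$ such that $\frac12\Delta$ contains the domain of the cubic. A *thin map* over $\Omega$ is a bounded holomorphic map

$$F=(h,k):\Omega\times\Delta\to\mathbb C\times\tfrac12\Delta.$$

Its *one-dimensional part* is $f_F=h(\cdot,0)$. Its *thinness* is $\epsilon(F)=\sup|\partial_yF|$. We say that $F$ is *near* $f$ if $\|f_F-f\|$ and $\epsilon(F)$ are small. Orbits are written $z_i=(x_i,y_i)$.

### 5.1 Renormalization along an itinerary

**Lemma 5.1.** *Fix an itinerary of $f$, and let $F$ be near $f$. For each $(x,y)\in\hat\Omega\times\Delta$ there is a unique orbit $z_{-r},\dots,z_M$ with $x_0=a(x)$, $y_{-r}=y$, and $x_{-i}$ close to $\psi_i(x)$ for $0\le i\le r$. The map*

$$\hat F(x,y)=\big(a^{-1}(x_M),\,y_{M-r}\big)$$

*is thin and depends holomorphically on $F$. It satisfies $F^M\circ z_0=z_0\circ\hat F$ on $\hat{\mathcal N}\times\Delta$, and*

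$$\|f_{\hat F}-a^{-1}f_F^Ma\|\le C\epsilon(F),\qquad \epsilon(\hat F)\le C\epsilon(F)\sup|\partial_yy_0|\le C\epsilon(F)^{r+1}.$$

*Proof.* Write $\epsilon=\epsilon(F)$. The $y$-coordinates are Lipschitz functions of the earlier $x$-coordinates, and they enter $h$ with derivative at most $\epsilon$. Since $f'\neq0$ on the backward pieces, the contraction principle gives the orbit. The conjugacy equation follows from uniqueness and Definition 3.1(3). The first estimate is immediate.

Now vary $y$ with $x$ fixed, so that $\delta x_0=0$. By induction on $i$,

$$\delta x_{-i}=O(\epsilon)\,\delta y_{-i},\qquad \delta y_{-i+1}=O(\epsilon)\,\delta y_{-i}.$$

Thus $\partial_yy_0=O(\epsilon^r)$. Finally, $\hat F$ depends on $y$ only through $y_0$, with derivative $O(\epsilon)$. ∎

For the operator $R$, we use the affine map that normalizes $Rf_F$.

### 5.2 Distortion

**Definition 5.2.** A thin map $F$ is a *renormalization of $H$ of period $T$* if there is an injective holomorphic map $\Phi:\Omega\times\Delta\to\mathbb C^2$ with $H^T\circ\Phi=\Phi\circ F$ on $\mathcal N\times\Delta$. Put $\rho=\det D\Phi$. The renormalization has *distortion at most $D$* if

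$$\operatorname{osc}\log|\rho|\le D\qquad\text{and}\qquad \epsilon(F)\le e^D|b|^T.$$

The chain rule gives

$$\det DF=b^T\rho/(\rho\circ F)\quad\text{on }\mathcal N\times\Delta.\tag{5.1}$$

**Lemma 5.3.** *If $F$ is a renormalization of period $T$ and distortion at most $D$, then $\hat F$ is a renormalization of period $MT$. Its distortion is at most*

$$2D+C+(M-1-r)\,T\,\big|\log|b|\big|.$$

*Proof.* Put $\hat\Phi=\Phi\circ z_0=H^{rT}\circ\Phi\circ z_{-r}$. This map is injective, because $H$ and $\Phi$ are. Computing its Jacobian in two ways gives

$$\hat\rho=\rho(z_0)\,a'\,\partial_yy_0=b^{rT}\rho(z_{-r})\,\partial_xx_{-r}.$$

The factor $\partial_xx_{-r}$ is close to $\psi_r'$, so it is bounded above and below. Hence $\operatorname{osc}\log|\hat\rho|\le D+C$ and $|\partial_yy_0|\le Ce^D|b|^{rT}$. Now apply Lemma 5.1. ∎

### 5.3 Entropy

For a real renormalization $F$, let $\operatorname{ent}(F)$ be its entropy on the set of complete real orbits in $I\times\Delta$.

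**Lemma 5.4.** *If the itinerary of $f$ is simple and $F$ is near $f$, then $\operatorname{ent}(F)\le\operatorname{ent}(\hat F)/M$.*

*Proof.* The $x$-coordinates of an $F$-orbit form a pseudo-orbit of $f$. Consider a typical orbit of an ergodic measure.

Suppose first that it enters $a(\hat I)\times\Delta$. Then it returns there every $M$ steps and follows the pieces in between. By recurrence it does so in the past as well. By the uniqueness in Lemma 5.1, it comes from a complete orbit of $\hat F$. So the entropy of the measure is at most $\operatorname{ent}(\hat F)/M$.

Otherwise the orbit is an attracting cycle, or it stays close to $Y$. In the second case it is shadowed by a complete $f$-orbit in $Y$. Two $F$-orbits with the same shadow satisfy $\sup|\delta y_i|\le C\sup|\delta x_i|$. By expansion, they also satisfy $\sup|\delta x_i|\le C\epsilon(F)\sup|\delta y_i|$. So they coincide, and the measure has zero entropy. The variational principle completes the proof. ∎

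## 6 The Splitting of the Critical Point

The next lemma is the point at which the plane differs from the interval.

**Lemma 6.1 (Splitting estimate).** *Let $f$ have a double fold with itinerary $\mathcal E$, and let $F$ be a thin map near $f$. Put $\epsilon=\epsilon(F)$, $\hat p=p(f_{\hat F})$ and $\hat q=q(f_{\hat F})$. There is a holomorphic function $\sigma=\sigma(F)=O(\epsilon)$ such that*

$$\hat q=\sigma+O\big((|\hat p|+\epsilon)^2\big).\tag{6.1}$$

*Suppose in addition that $F$ is a renormalization of period $T$ and distortion at most $D$, and that $e^{3D}|b|^T$ is small. Then*

$$\big|\log|\sigma|-T\log|b|\big|\le 3D+C.\tag{6.2}$$

*Proof.* Let $X_0$ and $X_1$ be the critical points of $f_F$ near the two folds. Consider the orbit of Lemma 5.1 with $y=0$, as a function of $x$ near $0$. Primes denote derivatives in $x$. All the error terms below are holomorphic, so they may be differentiated.

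Write $x_M=\Psi(x_2,y_2)$. Then $\Psi_x$ is bounded away from zero and $\Psi_y=O(\epsilon)$. By the chain rule,

$$x_M'=\Psi_x\cdot Q,\qquad Q=x_1'B+S,$$

where

$$B=f_F'(x_1)+O(\epsilon),\qquad S=a'\,h_y(z_1)\,k_x(z_0)+O(\epsilon^2).$$

The function $x_1'$ has a simple zero $x_*$, and $a(x_*)=X_0+O(\epsilon)$. At this point $B'=O(\epsilon)$. Hence, at $x_*$,

$$Q=S=O(\epsilon),\qquad Q'=x_1''B+O(\epsilon),\qquad Q''=x_1'''B+O(\epsilon).$$

In particular, $Q''=O(|Q'|+\epsilon)$ at $x_*$.

In the normalizing coordinate $t$ we have $Q=u\cdot(t^3+\hat pt+\hat q)$, with $u$ bounded above and below. Let $t_*$ correspond to $x_*$. The last estimate becomes $t_*=O(|t_*|^2+|\hat p|+\epsilon)$. As $t_*$ is small, $t_*=O(|\hat p|+\epsilon)$. Evaluating $Q$ at $x_*$ gives

$$\hat q=S(x_*)/u(x_*)+O\big((|\hat p|+\epsilon)^2\big).$$

Moreover $B(x_*)=O(|\hat p|+\epsilon)$, so $x_1(x_*)=X_1+O(|\hat p|+\epsilon)$. Put $Y_1=k(X_0,0)$. Then (6.1) holds with

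$$\sigma=\frac{a'}{u(x_*)}\,h_y(X_1,Y_1)\,k_x(X_0,0).$$

For (6.2), note that $h_x=O(\epsilon)$ at the points $(X_0,0)$ and $(X_1,Y_1)$. So at both points $\det DF=-h_yk_x+O(\epsilon^2)$. By (5.1) and the smallness assumption, $|h_yk_x|\ge\frac12e^{-D}|b|^T$ at both points.

Since $|k_x|\le C$ and $|h_y|\le e^D|b|^T$, we obtain

$$|h_y(X_1,Y_1)|\ge C^{-1}e^{-D}|b|^T,\qquad |k_x(X_0,0)|\ge\tfrac12e^{-2D}.$$

This gives the lower bound for $|\sigma|$. The upper bound follows from $\sigma=O(\epsilon)$. ∎

For one-dimensional maps, (6.1) reads $q=O(p^2)$. In the plane we will choose $\hat p$ of order $|\sigma|^{2/3}$, so that $\sigma$ is the dominant term.

## 7 The Passage near the Fixed Point

### 7.1 Admissible families

We use two *base families* $f_\lambda$. The parameter $\lambda=(\lambda_1,\lambda_2,w)$ ranges over a small polydisk $N$ about $0$. In both families,

$$(\ell,p)(\mathcal Ef_\lambda)=(\lambda_1,\lambda_2).$$

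- The *cubic family* consists of the cubic polynomials near the one fixed in Section 4. It does not depend on $w$.
- The *return family* consists of the maps $\mathcal G\xi$, for $\xi\in W^u$ near $\xi_*$, with $w=\log\big(q_\infty(\xi)/q_\infty(\xi_*)\big)$. We identify $\xi$ with its coordinates.

Propositions 4.2 and 4.4 justify these coordinates. By (6.1), $\mathcal Ef_\lambda\in W^s$ when $\lambda_1=\lambda_2=0$. We take $N$ so small that Lemmas 5.1, 5.4 and 6.1 apply throughout.

**Definition 7.1.** Let $H_\lambda$, $\lambda\in N$, be a holomorphic family of maps (1.1), with Jacobian $b(\lambda)$. Let $F_\lambda$ be a holomorphic family of renormalizations of $H_\lambda$, of period $T$ and distortion at most $D$. Put $S=-T\log|b(0)|$. The family is *$\eta$-admissible* over a base family if, for some $L>0$:

- (A1) $\|f_{F_\lambda}-f_\lambda\|\le\eta$;
- (A2) $\big|T\log\big(b(\lambda)/b(0)\big)-Lw\big|\le\sqrt\eta\,L$;
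- (A3) $D+1\le\eta L$ and $L\le\eta S$.

Condition (A2) says that the Jacobian over one period varies enormously with $w$. For small $\eta$, these conditions give

$$|b|^T=e^{-S(1+O(\eta))},\qquad \epsilon(F_\lambda)\le e^{-0.9S}.$$

### 7.2 The inclination lemma

**Lemma 7.2.** *Let $\Sigma_w(\mu)$ be a holomorphic family in the box, with $\mu$ in a ball of $\mathbb C^3$ and $w$ in a closed disk. Assume that each $\Sigma_w$ crosses $W^s$ transversally at $\mu=0$. Let $F_{\mu,w}$ be a holomorphic family of thin maps with $\|f_{F_{\mu,w}}-\Sigma_w(\mu)\|\le C\eta$ and thinness at most $\epsilon_0\le\eta$. Let $f_i$ be the one-dimensional part of the $i$-th renormalization along $R$.*

*There is $\theta<1$ such that the following holds for small $\eta$ and large $K$. There is a holomorphic map $\mu(\xi,w)=O(\eta+\theta^K)$, defined for $\xi\in W^u$ near $\xi_*$, for which $f_0,\dots,f_K$ lie in the box and*

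$$\|f_K-\xi\|\le C\theta^K,\qquad |\mu(\xi,w)-\mu(\xi_*,w)|\le C\theta^K,$$

$$p(f_0)=O(|\Lambda|^{-2K}+\epsilon_0),\qquad q(f_0)=\Lambda^{-3K}q_\infty(\xi)\,e^{\beta(w)+o(1)}+O(\epsilon_0).\tag{7.1}$$

*Here $\beta$ is holomorphic and uniformly bounded, and $o(1)\to0$ uniformly as $K\to\infty$.*

*Proof.* By Lemma 5.1, $f_{i+1}=Rf_i+O(\epsilon_i)$, where $\epsilon_{i+1}\le C\epsilon_i^2$. The error is holomorphic in the parameters.

Fix $w$ and apply the graph transform. After a bounded number of steps, a part of the family is a graph of small slope over the unstable side of the box. By the Cauchy estimates, the errors preserve this property at every later step. The $i$-th graph lies within $C\theta^i$ of $W^u$, and the transition from each graph back to the previous one is a contraction.

Choose $\mu$ so that $f_K$ has the same unstable coordinate as $\xi$. This gives the first two estimates. It also gives

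$$\|f_i-g\|\le C(\theta^i+\theta^{K-i}),\qquad \|f_i(\xi,w)-f_i(\xi_*,w)\|\le C\theta^{K-i},$$

and $f_{K-j}\to R^{-j}\xi$ for each fixed $j$.

So $\sum_{i<K}\log\big(A(f_i)/\Lambda\big)$ is bounded. The difference between its values at $\xi$ and at $\xi_*$ converges to

$$\sum_{j\ge1}\log\frac{A(R^{-j}\xi)}{A(R^{-j}\xi_*)}.$$

Solve (3.1) backward from $f_K$. The errors are then contracted and add up to $O(\epsilon_0)$. Together with (3.2), this gives (7.1). ∎

### 7.3 The inductive step

**Proposition 7.3.** *Let $\eta$ be small, and let $F_\lambda$ be $\eta$-admissible over either base family. There are an integer $K$ and a real holomorphic map $\xi\mapsto\lambda(\xi)\in\frac12N$ with the following property. The map $F_{\lambda(\xi)}$ can be renormalized along $\mathcal E$, then $K$ times along $R$, and then along $\mathcal G$. The resulting family is $\eta$-admissible over the return family.*

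*This can be done in two ways that give disjoint ranges of the Jacobian $b$.*

*Proof.* By (A3), $L\ge\eta^{-1}$ and $S\ge\eta^{-2}$. Let $\hat F_\lambda$ be the renormalization along $\mathcal E$. Its thinness is at most $\epsilon_0=e^{-2S}$.

By (6.2), the function

$$B(\lambda)=\log\frac{\sigma(\lambda)}{\sigma(0)}-T\log\frac{b(\lambda)}{b(0)}$$

is holomorphic, and its real part is $O(D+1)$. So $B$ and its derivatives are $O(\eta L)$ on $\frac34N$. By (A2),

$$\log\big(\sigma(\lambda)/\sigma(0)\big)=Lw+O(\sqrt\eta\,L).\tag{7.2}$$

*Step 1: the choice of $K$.* Since $\Lambda<-1$, we can choose $K$ so that

$$\kappa=\log\frac{\Lambda^{-3K}q_\infty(\xi_*)}{\sigma(0)}$$

is real and lies in $[0,12\log|\Lambda|)$. There are two such integers, and they differ by $2$. Each is comparable to $S$, and $|\Lambda|^{-3K}=e^{-S(1+O(\eta))}$. In particular, $L\theta^K\le\eta$.

*Step 2: an auxiliary parameter.* Fix a real $e\in\mathcal B(\Omega)$ with $dq(e)\ne0$ near $g$. Add $\tau e(x)$ to the first component of $\hat F_\lambda$. For each $w$, the disk

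$$\mu=(\lambda_1,\lambda_2,\tau)\longmapsto\mathcal Ef_\lambda+\tau e$$

is transversal to $W^s$, provided that $e$ is also chosen with $d\ell(e)=dp(e)=0$ at $\mathcal Ef_0$. Lemma 7.2 gives $(\lambda_1,\lambda_2,\tau)$ as a function of $(\xi,w)$. It remains to choose $w$ so that $\tau=0$.

Let $\hat p$ and $\hat q$ refer to $\hat F_\lambda$. Then $\tau$ is comparable to $q(f_0)-\hat q$, and $\hat p=p(f_0)+O(\tau)$. By (6.1) and (7.1),

$$|\tau|\le C(e^{-0.9S}+|\tau|^2).$$

As $\tau$ is small, $\tau=O(e^{-0.9S})$. Hence $|\hat p|\le e^{-0.6S}$, and (6.1) gives $\hat q=\sigma(\lambda)(1+o(1))$.

So $\tau=0$ is equivalent to the holomorphic equation

$$\log\frac{\sigma(\lambda)}{\sigma(0)}=\kappa+\log\frac{q_\infty(\xi)}{q_\infty(\xi_*)}+\beta(w)+o(1).\tag{7.3}$$

Here $o(1)$ tends to zero uniformly as $\eta\to0$. Its convergence is exponential in $K$, since the bounds in the proof of Lemma 7.2 are geometric. So it is $O(\eta)$.

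*Step 3: the solution.* The right side of (7.3) is bounded, and the left side is given by (7.2). By Rouché's theorem there is a unique solution $w(\xi)=O(\sqrt\eta)$. It is holomorphic in $\xi$, and real for real $\xi$. This defines $\lambda(\xi)\in\frac12N$.

The $w$-derivative of the left side is $L(1+O(\sqrt\eta))$, while both sides vary by $O(1)$ with $\xi$. Therefore

$$\lambda(\xi)-\lambda(\xi_*)=O(1/L).$$

Along the solution, $B$ and $\beta$ thus vary by $O(\eta)$. Subtracting (7.3) at $\xi_*$ from (7.3) at $\xi$, we get

$$T\log\frac{b(\lambda(\xi))}{b(\lambda(\xi_*))}=\log\frac{q_\infty(\xi)}{q_\infty(\xi_*)}+O(\eta).\tag{7.4}$$

*Step 4: admissibility.* Since $\tau=0$, all the maps involved are true renormalizations of $H_{\lambda(\xi)}$. The $K$-th one is near $\xi$, so it can be renormalized along $\mathcal G$. Let $T'$ be the final period, and put $L'=T'/T\ge2^{mK}$.

Condition (A1) holds because the error is $O(\theta^K)$. Condition (A2) follows on multiplying (7.4) by $L'$, because $C\eta\le\sqrt\eta$.

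For (A3), apply Lemma 5.3. The two-fold step gives distortion $O(S)$. Each later step at most doubles the distortion and adds a constant. So $D'\le C2^KS$. As $m\ge3$ and $K$ is comparable to $S$, we get $D'+1\le\eta L'$. Also $S'\ge\frac12L'S\ge L'/\eta$.

Finally, the two choices of $K$ change $\kappa$ by $6\log|\Lambda|$. The estimates of Step 3 show that they change $T\log|b|$ by the same amount, up to $O(\eta)$. Within each new family, $T\log|b|$ varies only slightly, by (7.4) and the smallness of $N$. So the two ranges of $b$ are disjoint. ∎

## 8 Infinitely Many Sinks

**Theorem 8.1.** *For every $b_0>0$ there are uncountably many real parameters $(a_1,a_2,b)$ with $0<b<b_0$ for which the map (1.1) has zero entropy and infinitely many hyperbolic attracting cycles. The same holds with $-b_0<b<0$.*

*Proof.* Fix $\eta$ as in Proposition 7.3. Take $L=1/\eta$, and take a real number $b(0)\neq0$ of the desired sign with $|b(0)|$ very small. For the cubic base family, put

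$$H_\lambda(x,y)=\big(f_\lambda(x)-b(0)e^{Lw}y,\;x\big).$$

Each $H_\lambda$ is its own renormalization, with $T=1$, $\Phi=\mathrm{id}$ and $D=0$. This family is $\eta$-admissible.

Apply Proposition 7.3 indefinitely, making either of the two choices at each stage. The real points of the closed polydisks $\frac12\overline N$ give a nested sequence of nonempty compact sets of parameters. Let $H$ lie in their intersection. Different sequences of choices give different Jacobians, so there are uncountably many such maps.

By compactness, $H$ has a compatible sequence of real renormalizations $F_1,F_2,\dots$, all near $G_*$. Their periods $T_j$ tend to infinity.

*Sinks.* Each $F_j$ has an attracting fixed point near that of $G_*$. The chart $\Phi_j$ sends it to a sink of $H$ that is fixed by $H^{T_j}$.

For $i>j$, the $i$-th sink corresponds to an orbit of $F_j$ that alternates between the two folds. Since $\Phi_j$ is injective, this sink is not fixed by $H^{T_j}$. So the sinks are pairwise distinct.

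*Entropy.* Because $b$ is small and the interval $I$ of the cubic is large, every bounded real orbit of $H$ lies in $I\times\Delta$. All the itineraries used are simple, by Lemma 4.5. Lemma 5.4 therefore gives

$$\operatorname{ent}(H)\le\operatorname{ent}(F_j)/T_j.$$

The maps $F_j$ have uniformly bounded derivatives on their real invariant sets, so $\operatorname{ent}(F_j)$ is bounded. Letting $j\to\infty$ gives $\operatorname{ent}(H)=0$. ∎

**Remark 8.2.** Every $T_j$ is a power of two. So the periods of the sinks are powers of two, and they are unbounded. This agrees with the description of the set of periods in [CPT].

The construction also shows what happens to the renormalizations.

**Corollary 8.3.** *For the maps in Theorem 8.1, a subsequence of the renormalizations converges to a degenerate map. Its one-dimensional part has three nondegenerate critical points with three distinct critical values, although $H$ is an arbitrarily small perturbation of a bimodal polynomial.*

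*Proof.* We have $\epsilon(F_j)\to0$. By Montel's theorem, a subsequence of the $F_j$ converges locally uniformly. The one-dimensional part of the limit is close to $G_*$, and $G_*(c_1)<G_*(c_3)<G_*(c_2)$. ∎
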